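\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\,\mathrm d}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\EH}{\mathcal E_H}
\newcommand{\FT}{\mathcal F_T}
\newcommand{\eH}{e_H}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\1}{\mathbf 1}
\newcommand{\Ot}{\widetilde O}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[Condensation of self-gravitating bosons]
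{Condensation of self-gravitating bosons at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ non-relativistic bosons with an attractive Newton interaction of strength $1/N$, enclosed in a ball of volume proportional to $N$, at a fixed temperature $T>0$. We compute the limit of the free energy per particle and prove that the canonical Gibbs state exhibits Bose--Einstein condensation below a critical temperature $T_c$, and none above it. The transition is continuous at high density and of first order at low density, with an explicit tricritical point. Below $T_c$ we also identify the limit of the one-particle density matrix. It is a mixed state of infinite rank, which describes a Hartree ground state whose center is a Gaussian random variable with explicit variance.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the \emph{self-gravitating Bose gas at positive temperature}. At zero temperature such a gas forms a \emph{boson star}, whose profile minimizes the gravitational Hartree energy. We ask what becomes of the star when the system is heated, and we answer this question starting from the $N$-body Schr\"odinger operator.

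Fix $v>0$ and let $\Lambda=B(0,L)\subset\R^3$ be the ball of volume $|\Lambda|=vN$. On the symmetric functions in $L^2(\Lambda^N)$ we consider the Hamiltonian
\[
H_N:=-\sum_{j=1}^N\Delta_j-\frac1N\sum_{i<j}\frac1{|x_i-x_j|}
\]
with Dirichlet boundary conditions. The \emph{Gibbs state} and the \emph{free energy} at temperature $T$ are
\[
\Gamma_N:=Z_N^{-1}e^{-H_N/T},\qquad F_N(T):=-T\log Z_N,\qquad Z_N:=\tr e^{-H_N/T}.
\]
The \emph{one-particle density matrix} $\rho_N$ is the partial trace of $\Gamma_N$ over $N-1$ particles. We regard it as an operator of trace one on $L^2(\R^3)$. \emph{Bose--Einstein condensation}, in the sense of Penrose and Onsager, means that the operator norm $\|\rho_N\|$ stays away from zero as $N\to\infty$. The diagonal of $\Gamma_N$ is a probability density for the positions, and makes the \emph{empirical measure} $\nu:=\frac1N\sum_j\delta_{x_j}$ a random variable.

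\begin{remark}
The factor $1/N$ is a choice of units. By a dilation, the Hamiltonian with coupling constant one in a ball of radius $L/N$ is equivalent to $N^2H_N$. The regime is the one in which the binding energy of a star and the free energy of the ideal gas have the same order of magnitude. The star has a size of order one, while $L\to\infty$ and the spectral gap of the Laplacian closes.
\end{remark}

For gravitating \emph{fermions}, the free energy was derived from the $N$-body problem by Hertel and Thirring in 1971, see \cite{HT,HNT}, and the resulting phase transition was established in \cite{Me}. For gravitating \emph{bosons}, the many-body results we know of concern the bottom of the spectrum, see \cite{LY,LNR,BS}. The Hartree ground state which appears there was constructed by Lieb \cite{Li}. Thermal effects were studied by Aki, Dolbeault and Sparber \cite{ADS}, who add a prescribed entropy such as $-\tr\rho^p$ to the Hartree energy. They find a temperature above which the minimizers are mixed states, and a maximal temperature for their existence. The semi-classical limit of that model is treated in \cite{CHS}. The entropy of the Bose gas itself is outside this framework.

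Condensation at positive temperature has been proved for \emph{repulsive} interactions in the Gross--Pitaevskii and mean-field limits \cite{DSY,DS,DNN}, and has recently been announced for dilute hard spheres in the thermodynamic limit \cite{OA}. In these works the shape and the position of the condensate are dictated by the container or the trap. In our situation the condensate binds itself, and its position is one of the unknowns.

On the physics side, self-gravitating bosons at positive temperature have been studied with approximate equations of state or classical fields, see \cite{IR,BN,VPB}. In particular, the general relativistic computations of \cite{BN} use a volume proportional to $N$. They give a continuous transition, and a first order one only in a strongly relativistic regime. A first order transition between a gas and a soliton was predicted for attractive bosons in one dimension in~\cite{HOC}.

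\medskip
Our aim is to derive the phase diagram of $H_N$, and then to determine the condensate. To state the result, let $D(\sigma):=\iint|x-y|^{-1}\sigma(\mathrm dx)\,\sigma(\mathrm dy)$ and
\[
\EH[u]:=\int_{\R^3}|\nabla u|^2\D x-\frac12\,D(|u|^2)\;.
\]
By \cite{Li}, the minimum of $\EH$ under the constraint $\|u\|_{L^2}^2=m$ equals $-\eH m^3$ for a constant $\eH>0$. Up to phases and translations it is attained at a unique positive radial function $Q_m$. We set $Q_0=0$. The ideal Bose gas enters through the functions
\[
\Pi_T(\mu):=v\,T\Big(\frac T{4\pi}\Big)^{3/2}\Li_{5/2}(e^{\mu/T}),\qquad
\varphi_T(m):=\sup_{\mu\le0}\big(\mu\,m-\Pi_T(\mu)\big),
\]
where $\Li_s(z)=\sum_{k\ge1}k^{-s}z^k$. The \emph{limiting free energy} is
\[
f(T):=\min_{0\le m\le1}\FT(m),\qquad \FT(m):=-\eH m^3+\varphi_T(1-m)\;.
\]
Finally we define the condensation temperature of the ideal gas and the \emph{tricritical volume} by
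\[
T_0:=4\pi\,\big(v\,\zeta(\tfrac32)\big)^{-2/3},\qquad v_*:=\zeta(\tfrac32)^2\,(3\eH)^{-3/2}.
\]

\begin{theorem}\label{theo}
Let $v>0$. There is a critical temperature $T_c\in[T_0,\infty)$ such that the following properties hold.
\begin{itemize}
\item[(i)] For every $T>0$, $\lim_{N\to\infty}F_N(T)/N=f(T)$.
\item[(ii)] For $T\ne T_c$, $\FT$ has a unique minimizer $M=M(T)$. It vanishes if $T>T_c$. If $T<T_c$, it is the largest solution in $(0,1)$ of
\[
M+v\Big(\frac T{4\pi}\Big)^{3/2}\Li_{3/2}\big(e^{-3\eH M^2/T}\big)=1\;.
\]
If $v\le v_*$, then $T_c=T_0$ and $M(T)\to0$ as $T\uparrow T_c$. If $v>v_*$, then $T_c>T_0$, and both $M$ and $f'$ jump at $T_c$.
\item[(iii)] If $T>T_c$, then $\|\rho_N\|\to0$.
\item[(iv)] If $T<T_c$, then $\rho_N$ converges in operator norm to
\begin{equation}\label{limit}
\rho_\infty:=\Big(\frac\alpha\pi\Big)^{3/2}\int_{\R^3}|Q_M(\cdot-y)\rangle\langle Q_M(\cdot-y)|\,e^{-\alpha|y|^2}\D y,\qquad
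\alpha:=\frac{2\pi M(1-M)}{3\,v\,T}\;.
\end{equation}
Moreover $\nu$ converges in law, for the vague topology, to $Q_M^2(\cdot-X_\infty)$, where $X_\infty$ has the density $(\alpha/\pi)^{3/2}e^{-\alpha|y|^2}$.
\end{itemize}
\end{theorem}

Thus, below $T_c$, a single star made of $MN$ particles coexists with a thermal halo. The Gaussian in \eqref{limit} is the Boltzmann weight of the star in the gravitational field of a uniform halo. Assertion (ii) shows that a first order transition already occurs in Newtonian gravity.

Assertions (i)--(iii), and the shape of the star, are obtained by a variational argument. Its main tool is a localization with respect to the empirical measure. Localizations of this kind were used at zero temperature in \cite{BS}. Ours relies on Maurey's sampling argument \cite{Pi}, and the entropy is handled by the Brown--Kosaki inequality, as in \cite{ADS}.

The position of the star is the main difficulty. A displacement of order one changes the free energy by an amount of order one, whereas $F_N$ is of order $N$ and the boundary effects are of order $N^{2/3}$. We therefore work with the Feynman--Kac representation of $\Gamma_N$ as a gas of Brownian loops. We show that all long loops lie near the star, translate them, and rearrange a few of the short loops. The cost of this operation can be computed up to $o(1)$ without expanding $F_N$. Comparing a Gibbs measure with a deformed copy of itself is a classical idea in the study of continuous symmetries, cf.~\cite{FP}.

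\medskip
The plan of the paper is the following. Section~\ref{sec:basic} contains preliminary estimates and the proof of~(ii). Assertions (i) and (iii) are proved in Section~\ref{sec:free}. In Section~\ref{sec:loops} we show that long loops are confined to the star. This is used in Section~\ref{sec:shift} to prove a \emph{translation inequality}, from which (iv) is deduced in Section~\ref{sec:mixed}. Section~\ref{sec:concl} lists some comments and open questions, and an exponential estimate for Brownian bridges is proved in the appendix.

\section{Basic properties of the limiting free energy}\label{sec:basic}

We write $b:=1/T$. The positive constants $c$, $C$ may depend on $v$ and $T$, but never on $N$, which is always assumed to be large.

\subsection{Ground states and regularized Coulomb norms}

The function $Q_m(x)=m^2Q_1(mx)$ is smooth, decays exponentially together with its gradient, and solves
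\[
-\Delta Q_m-\big(Q_m^2*|\cdot|^{-1}\big)\,Q_m=-3\eH m^2\,Q_m\;.
\]
We use the following consequence of Lenzmann's nondegeneracy theorem \cite{Le}, which is proved in \cite[Section 2.3]{FRS}: if $\|u\|_{L^2}=1$, then $\EH[u]+\eH\ge c\inf_{y,\theta}\|u-e^{i\theta}Q_1(\cdot-y)\|_{H^1}^2$. By the Hardy--Littlewood--Sobolev and Sobolev inequalities, and by scaling, this gives
\begin{equation}\label{stab}
\EH[u]+\eH m^3\ge c\,\inf_{y\in\R^3}D\big(|u|^2-Q_m^2(\cdot-y)\big)\qquad\text{if }\|u\|_{L^2}^2=m\;.
\end{equation}

For $0<s\le1$ we split $|x|^{-1}=w_s(x)+\tilde w_s(x)$, where $\tilde w_s(x):=e^{-|x|/s}/|x|$. Then
\[
0<w_s\le\min(s^{-1},|x|^{-1}),\qquad|\nabla w_s|\le\tfrac12\,s^{-2},\qquad\tilde w_s\le s\,|x|^{-2},
\]
and the Fourier transform of $w_s$ is $4\pi|k|^{-2}(1+s^2|k|^2)^{-1}$. For finite signed measures we set
\[
\langle\sigma,\sigma'\rangle_s:=\int(w_s*\sigma)\D\sigma',\qquad[\sigma]_s:=\langle\sigma,\sigma\rangle_s^{1/2},\qquad[\sigma]:=[\sigma]_1\;.
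\]
These norms are monotone on positive measures. The Fourier representation shows that
\begin{equation}\label{norms}
[\sigma]\le[\sigma]_s\le D(\sigma)^{1/2},\qquad\|w_s*\sigma\|_{L^\infty}\le s^{-3/2}\,[\sigma]\;,
\end{equation}
and that $[\,\cdot\,]$ is equivalent to the norm dual to $\|\nabla g\|_{L^2}+\|\Delta g\|_{L^2}$. In particular
\begin{equation}\label{test}
\Big|\int g\D\sigma\Big|\le C\,\big(\|\nabla g\|_{L^2}+\|\Delta g\|_{L^2}\big)\,[\sigma]\qquad\forall\,g\in C_c^\infty(\R^3)\;.
\end{equation}
By duality and Hardy's inequality, multiplication by $\chi((\cdot-y)/R)$, for a fixed $\chi\in C_c^\infty(\R^3)$, is bounded for $[\,\cdot\,]$, uniformly in $y\in\R^3$ and $R\ge1$.

\subsection{Critical temperature and tricritical point}

\begin{proposition}\label{phase}
Assertion (ii) of Theorem~\ref{theo} holds. Moreover, if $T\ne T_c$,
\begin{equation}\label{coerc}
\FT(m)-f(T)\ge c\,D(Q_m^2-Q_M^2)\qquad\forall\,m\in[0,1]\;.
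\end{equation}
\end{proposition}

\begin{proof}
For $m>0$, the chemical potential $\mu_T(m):=\varphi_T'(m)$ solves $\Pi_T'(\mu)=m$ if $m<\Pi_T'(0)=(T/T_0)^{3/2}$, and vanishes otherwise. Hence, on $(0,1)$, the derivative $\FT'(m)=-3\eH m^2-\mu_T(1-m)$ has the sign of
\[
J_T(m):=m-1+\Pi_T'(-3\eH m^2)\;.
\]
For $y>0$ we have
\[
\frac{\mathrm d}{\mathrm dy}\Li_{3/2}(e^{-y^2})=-2y\Li_{1/2}(e^{-y^2})=-\frac4{\sqrt\pi}\int_0^\infty\frac{y^2}{e^{y^2(1+t^2)}-1}\D t\;.
\]
The right hand side is strictly increasing in $y$ and tends to $-2\sqrt\pi$ as $y\to0$. Therefore $J_T$ is strictly convex on $[0,1]$, and
\[
J_T(1)>0,\qquad J_T(0)=(T/T_0)^{3/2}-1,\qquad J_{T_0}'(0)=1-(v/v_*)^{1/3}.
\]
It follows that $\FT$ has at most one local minimum in $(0,1]$, namely the right endpoint of the interval $\{J_T<0\}$. This point is smaller than $1$. There $J_T'>0$, and so $\FT''>0$.

The function
\[
G_T(m):=\FT(m)-\FT(0)=-\eH m^3-\int_{1-m}^1\mu_T(m')\D m'
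\]
is jointly continuous and non-decreasing in $T$. For $m>0$ it is strictly increasing in $T\in[T_0,\infty)$. Define $T_c:=\sup\{T:\min G_T<0\}$. We have $T_c\ge T_0$ because $J_T(0)<0$ for $T<T_0$, and $T_c<\infty$ because $\mu_T(1)\to-\infty$ as $T\to\infty$. For $T<T_c$ the minimizer is the positive local minimum found above. For $T>T_c$ we have $G_T>G_{T_c}\ge0$ on $(0,1]$, and $\FT'(0)>0$. Inequality \eqref{coerc} follows, since $D(Q_m^2-Q_M^2)$ is bounded by $C(m-M)^2$ if $M>0$, and by $Cm^3$ if $M=0$.

If $v\le v_*$, then $J_{T_0}>0$ and $G_{T_0}>0$ on $(0,1]$. Thus $T_c=T_0$ and $M(T)\to0$ as $T\uparrow T_c$. If $v>v_*$, then $\min G_{T_0}<0$, so $T_c>T_0$ and $J_{T_c}(0)>0$. Hence $M(T)$ stays away from zero as $T\uparrow T_c$, and tends to the positive minimizer $\bar M$ of $\mathcal F_{T_c}$. For $T>T_0$ and $m\le1$, the ratio $\mu_T(m)/T$ decreases with $T$, so that $\partial_T\mu_T(m)\le\mu_T(1)/T<0$. Consequently $f(T)-\varphi_T(1)\le G_T(\bar M)\le-c\,(T_c-T)$ for $T$ slightly below $T_c$. On the other hand $f(T)=\varphi_T(1)$ for $T\ge T_c$, and $T\mapsto\varphi_T(1)$ is smooth near $T_c$. Thus the derivative of the concave function $f$ jumps at~$T_c$.
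\end{proof}

From now on we fix $T\ne T_c$ and drop it from the notation. We write
\[
Q^y:=Q_M(\cdot-y),\qquad n_y:=(Q^y)^2,\qquad\mu_*:=\mu_T(1-M)<0\;,
\]
so that $\mu_*=-3\eH M^2$ if $T<T_c$. For $E\le0$ we shall need the function
\begin{equation}\label{phi}
\phi(E):=\sup_{\mu\le E}\big(\mu-\Pi(\mu)\big)=mE+\varphi(1-m),\qquad\text{where }m=\phi'(E)=\big(1-\Pi'(E)\big)_+\;.
\end{equation}
It is $1$-Lipschitz. If $T<T_c$, it is smooth near $\mu_*$ and $\phi'(\mu_*)=M$. If $T>T_c$, it is constant on $[\mu_*,0]$.

\section{Convergence of the free energy}\label{sec:free}

Let $\e:=N^{-1/20}$. In this section we determine the free energy and the shape of the star, but not yet its position.

\begin{proposition}\label{main3}
We have $|F_N/N-f|\le C\e$. Moreover there is a random variable $X$ with values in $N^{-1}\Z^3$, jointly distributed with the positions of the particles, such that
\[
\EE\,[\nu-n_X]^2\le C\e\qquad\text{and}\qquad\lim_{N\to\infty}\big\|\rho_N-\EE\,|Q^X\rangle\langle Q^X|\big\|=0\;.
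\]
\end{proposition}

This gives assertion (iii) of Theorem~\ref{theo}, and assertion (i) for $T\ne T_c$. Assertion (i) extends to $T_c$ because $F_N$ is monotone in $T$ and $f$ is continuous.

Let $(\lambda_j)_{j\ge1}$ be the Dirichlet eigenvalues of $\Lambda$. A Brownian loop of duration $t$, rooted at distance $d$ from $\partial\Lambda$, leaves $\Lambda$ with probability at most $Ce^{-cd^2/t}$. Hence
\begin{equation}\label{heat}
0\le|\Lambda|\,(4\pi t)^{-3/2}-\sum_je^{-t\lambda_j}\le CL^2/t\;.
\end{equation}

\begin{lemma}\label{upper}
We have $F_N\le N(f+C\e)$.
\end{lemma}

\begin{proof}
If $M>0$, let $u\in H^1_0(\Lambda)$ be obtained from $Q_M$ by a smooth cut-off at distance $L/2$ and normalization in $L^2$. If $M=0$, let $u$ be the first Dirichlet eigenfunction. The eigenvalues $\lambda_j'$ of the Dirichlet form on $\{u\}^\perp$ satisfy $\lambda_j\le\lambda_j'\le\lambda_{j+1}$. The corresponding eigenfunctions and $u$ form an orthonormal basis. Consider the $N$-particle basis vector with $\ell_0$ particles in $u$ and $\ell_j$ particles in the $j$-th eigenfunction. Its one- and two-particle density matrices are diagonal in the occupation number bases. As the interaction is attractive, its energy is at most
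\[
\ell_0\,\|\nabla u\|_{L^2}^2-\frac{\ell_0(\ell_0-1)}{2N}\,D(u^2)+\sum_{j\ge1}\ell_j\lambda_j'\;.
\]
If $|\ell_0/N-M|\le C\e$, the first two terms add up to at most $N(-\eH M^3+C\e)$.

Let $\mu=\mu_*-\e$, and give the sequences $(\ell_j)_{j\ge1}$ probabilities proportional to $\prod_je^{b\ell_j(\mu-\lambda_j')}$. By \eqref{heat}, the normalizing factor is $\exp(bN\Pi(\mu)+O(N^{2/3}))$, and $\sum_{j\ge1}\ell_j$ has mean $N\Pi'(\mu)+O(N^{2/3})$ and variance $O(N)$. Since $c\e\le1-M-\Pi'(\mu)\le C\e$, the number $\ell_0:=N-\sum_{j\ge1}\ell_j$ lies in $[MN,MN+C\e N]$ with probability at least $1/2$. Peierls' inequality, applied to these basis vectors, gives
\[
F_N/N\le-\eH M^3+\mu\,(1-M)-\Pi(\mu)+C\e\le f+C\e\;.\qedhere
\]
\end{proof}

For a probability measure $\sigma$ on $\R^3$, let $h_\sigma:=-(1-2\e)\Delta-w_\e*\sigma$, acting on $L^2(\R^3)$. We denote the bottom of the spectrum of an operator $h$ by $E(h)$, and the von Neumann entropy of a state $\Gamma$ by $S(\Gamma)$.

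\begin{lemma}\label{ideal}
Let $h=h_\sigma-B$, where $B$ is self-adjoint of rank at most one. Let $\Gamma$ be a state of $N$ bosons in $\Lambda$ with finite kinetic energy and one-particle density matrix $\rho$, $\tr\rho=1$. Then
\[
\tr(h\rho)-\tfrac TN\,S(\Gamma)\ge\phi(E(h))-C\e\;.
\]
\end{lemma}

\begin{proof}
By Jensen's inequality, $\int(w_\e*\sigma-\e)_+^{3/2}\le\int(|x|^{-1}-\e)_+^{3/2}=C\e^{-3/2}$. By the Cwikel--Lieb--Rozenblum bound, $-\e\Delta-w_\e*\sigma-B\ge-\e$ on a subspace of codimension $j_0\le C\e^{-3}$. The eigenvalues $E_j$ of the form of $h$ on $H^1_0(\Lambda)$ therefore satisfy $E_j\ge E(h)$ and $E_{j+j_0}\ge(1-3\e)\lambda_j-\e$. Let $\mu\le E(h)\le0$. The Gibbs variational principle in Fock space, with chemical potential $\mu-\e$, and \eqref{heat} give
\begin{align*}
N\tr(h\rho)-TS(\Gamma)&\ge(\mu-\e)N+T\sum_j\log\big(1-e^{-b(E_j-\mu+\e)}\big)\\
&\ge(\mu-\e)N-Cj_0\log N-(1-3\e)^{-3/2}N\,\Pi(\mu)\;.
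\end{align*}
Since $\Pi(\mu)\le\Pi(0)$, it remains to optimize over $\mu$.
\end{proof}

\begin{lemma}\label{field}
For every probability measure $\sigma$ there is a point $y_\sigma\in N^{-1}\Z^3$ such that
\[
\phi(E(h_\sigma))+\tfrac12\,[\sigma]_\e^2\ge f+c\,[\sigma-n_{y_\sigma}]_\e^2-C\e\;.
\]
\end{lemma}

\begin{proof}
Let $m$ be associated with $E=E(h_\sigma)$ as in \eqref{phi}. Choose $u\ge0$ with $\|u\|_{L^2}^2=m$ and $\langle u,h_\sigma u\rangle\le mE+\e$. Completing the square and using \eqref{norms}, we get
\[
\langle u,h_\sigma u\rangle+\tfrac12[\sigma]_\e^2\ge(1-4\e)\,\EH[u]+2\e\,\big(\|\nabla u\|_{L^2}^2-D(u^2)\big)+\tfrac12[\sigma-u^2]_\e^2\;.
\]
The second term on the right is at least $-C\e$. Hence
\[
\phi(E)+\tfrac12[\sigma]_\e^2-f\ge\big(\FT(m)-f\big)+\tfrac12\big(\EH[u]+\eH m^3\big)+\tfrac12[\sigma-u^2]_\e^2-C\e\;.
\]
We conclude by \eqref{stab}, \eqref{coerc} and the triangle inequality. Rounding the center to the lattice only costs $O(N^{-2})$.
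\end{proof}

\begin{proof}[Proof of Proposition~\ref{main3}]
\emph{Step 1: A partition of unity.}
Let $\Sigma$ be the set of averages of $\lceil N^{1/4}\rceil$ Dirac masses located in $N^{-1}\Z^3\cap B(0,2L)$. Then $\log|\Sigma|\le CN^{1/4}\log N$. Given a configuration in $\Lambda^N$, sample $\lceil N^{1/4}\rceil$ independent points from $\nu$. Their empirical measure $\sigma$ satisfies $[\nu-\sigma]_\e^2\le\e^{-1}N^{-1/4}$ on average. Since $[\delta_x-\delta_y]_\e^2\le\e^{-2}|x-y|$, rounding the points shows that $\min_{\sigma\in\Sigma}[\nu-\sigma]_\e^2\le CN^{-1/5}$. Define symmetric functions $\chi_\sigma>0$ on $\Lambda^N$ by
\[
\chi_\sigma^2:=\frac{\exp(-\sqrt N\,[\nu-\sigma]_\e^2)}{\sum_{\sigma'\in\Sigma}\exp(-\sqrt N\,[\nu-\sigma']_\e^2)}\;.
\]
The Gibbs variational principle on the finite set $\Sigma$ gives
\begin{equation}\label{soft}
\sum_\sigma\chi_\sigma^2\,[\nu-\sigma]_\e^2\le\min_\sigma\,[\nu-\sigma]_\e^2+N^{-1/2}\log|\Sigma|\le CN^{-1/5}.
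\end{equation}
Moreover $|\nabla_j\log\chi_\sigma|\le CN^{-1/2}\e^{-2}$, so that $\sum_{\sigma,j}|\nabla_j\chi_\sigma|^2\le CN^{1/5}$. Finally, moving one particle changes $\log\chi_\sigma$ by at most $CN^{-1/2}\e^{-1}$.

\step{Step 2: Lower bound.}
Let $p_\sigma=\tr(\chi_\sigma^2\Gamma_N)$ and $\Gamma_\sigma=\chi_\sigma\Gamma_N\chi_\sigma/p_\sigma$, and let $\rho_\sigma$ be the one-particle density matrix of $\Gamma_\sigma$. The Brown--Kosaki inequality \cite{BK} for the concave function $-x\log x$ yields $S(\Gamma_N)\le\sum_\sigma p_\sigma S(\Gamma_\sigma)+\log|\Sigma|$. By Hardy's inequality, $\frac1N\sum_{i<j}\tilde w_\e(x_i-x_j)\le-2\e\sum_j\Delta_j$. Hence, for every $\sigma$,
\[
H_N\ge-(1-2\e)\sum_j\Delta_j-\tfrac N2\,[\nu]_\e^2=\sum_j(h_\sigma)_j+\tfrac N2\,[\sigma]_\e^2-\tfrac N2\,[\nu-\sigma]_\e^2\;.
\]
Set $A_\sigma:=\tr(h_\sigma\rho_\sigma)-\frac TNS(\Gamma_\sigma)-\phi(E(h_\sigma))$. By Lemma~\ref{ideal}, $A_\sigma\ge-C\e$. We insert the IMS localization formula into $F_N=\tr(H_N\Gamma_N)-TS(\Gamma_N)$ and use \eqref{soft} and Lemma~\ref{field} to obtain
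\[
F_N/N\ge f+\sum_\sigma p_\sigma\big(A_\sigma+c\,[\sigma-n_{y_\sigma}]_\e^2\big)-C\e\;.
\]
With Lemma~\ref{upper}, this proves the estimate on $F_N$, and also
\begin{equation}\label{excess}
\sum_\sigma p_\sigma A_\sigma\le C\e,\qquad\sum_\sigma p_\sigma\,[\sigma-n_{y_\sigma}]_\e^2\le C\e\;.
\end{equation}
Given the positions, choose $\sigma$ with probability $\chi_\sigma^2$ and put $X:=y_\sigma$. Then $\EE\,[\nu-n_X]^2\le C\e$ by \eqref{soft} and \eqref{excess}.

\step{Step 3: The density matrix.}
Let $B=t\,|g\rangle\langle g|$, with $\|g\|_{L^2}=1$ and $|t|$ small. By Lemma~\ref{ideal},
\begin{equation}\label{tilt}
t\,\langle g,\rho_\sigma g\rangle\le A_\sigma+\phi(E(h_\sigma))-\phi(E(h_\sigma-B))+C\e\;.
\end{equation}
Let $h^y:=-\Delta-n_y*|\cdot|^{-1}$. Since $[\,|u|^2]_\e\le C\|u\|_{H^1}^2$ and $\|\tilde w_\e*n_y\|_{L^\infty}\le C\e$, we have
\[
\pm(h_\sigma-h^y)\le C\,\big(\e+[\sigma-n_y]_\e\big)\,(1-\Delta)\;.
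\]
Approximate ground states of $h_\sigma-B$ and $h^y-B$ are uniformly bounded in $H^1$, by Hardy's inequality. We may thus replace $h_\sigma$ by $h^{y_\sigma}$ in \eqref{tilt}, with an error $C(\e+[\sigma-n_{y_\sigma}]_\e)$. Next, uniformly in $g$ and $y$,
\[
\phi(E(h^y))-\phi(E(h^y-B))=t\,|\langle g,Q^y\rangle|^2+O(t^2)\;.
\]
For $T<T_c$ this is first order perturbation theory for the simple isolated eigenvalue $E(h^y)=\mu_*$, combined with $\phi'(\mu_*)=M$. For $T>T_c$ we have $Q^y=0$, and the left hand side vanishes for $|t|<|\mu_*|$. We average \eqref{tilt} over $\sigma$, use \eqref{excess} and take $t=\pm\e^{1/4}$. This gives
\[
\Big\|\sum_\sigma p_\sigma\rho_\sigma-\EE\,|Q^X\rangle\langle Q^X|\Big\|\le C\e^{1/4}.
\]
Finally, the kernel of $\Gamma_N$ is non-negative, and $\sum_\sigma\chi_\sigma(x,x_2,\dots,x_N)\,\chi_\sigma(x',x_2,\dots,x_N)=1+o(1)$ uniformly, by Step 1. The kernel of $\rho_N-\sum_\sigma p_\sigma\rho_\sigma$ is therefore bounded in modulus by $o(1)\,\rho_N(x,x')$, and its Hilbert--Schmidt norm tends to zero.
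\end{proof}

\section{Confinement of long loops}\label{sec:loops}

In the rest of the paper $T<T_c$, and we set
\[
\eta:=N^{-1/100},\qquad K:=\lceil(\log N)^2\rceil\;.
\]

\subsection{The loop representation}

Let $\mathbb W^\tau_{x,x'}$ be the Wiener measure on paths from $x$ to $x'$ in time $\tau$, with total mass $e^{\tau\Delta}(x,x')$. A \emph{loop of length $k$} is a continuous $kb$-periodic path $\omega$ in $\R^3$. Its $k$ \emph{strands} are the paths $[0,b]\ni t\mapsto\omega(t+lb)$, $0\le l<k$. Loops of length $k$ carry the measure $\mathbb L_k:=\int\mathbb W^{kb}_{x,x}\D x$. We write $\1_\Lambda(\omega)$ for the indicator that $\omega$ stays in $\Lambda$. The Feynman--Kac formula \cite{Gi,Si} reads
\begin{equation}\label{FK}
Z_N=\frac1{N!}\sum_{\varpi\in\mathfrak S_N}\int e^{\U}\prod_i\1_\Lambda(\omega_i)\,\mathbb L_{k_i}(\mathrm d\omega_i),\qquad
\U:=\frac1N\sum_{j<j'}\int_0^b\frac{\mathrm dt}{|x_j(t)-x_{j'}(t)|}\;.
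\end{equation}
Here the product runs over the cycles of the permutation $\varpi$. A cycle is labelled by its smallest element $i$, its length is $k_i$, and $x_1,\dots,x_N$ are all the strands. Formula \eqref{FK} defines a probability measure $\PP$ on permutations and loops, under which $(x_j(0))_j$ is distributed according to $\Gamma_N$. We draw $X$ from these positions as in Proposition~\ref{main3}. The measure $\nu_t:=\frac1N\sum_j\delta_{x_j(t)}$ is extended $b$-periodically in $t$.

The Coulomb singularity is controlled by the following estimate, which is proved in the appendix. Let $I$ be an interval of length at most $kb$, where $k\le N$, and let $(\sigma_t)$ be a measurable family of positive measures of mass at most one. For a path $\omega$ on $I$ and a kernel $w$, let
\[
\U_I[w]:=\int_I\Big((w*\sigma_t)(\omega(t))+\frac1N\sum_{l\ge1,\;t-lb\in I}w\big(\omega(t)-\omega(t-lb)\big)\Big)\D t,\qquad\U_I:=\U_I\big[|\cdot|^{-1}\big]\;.
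\]

\begin{lemma}\label{khas}
There is an absolute constant $C_0$ with the following property. If $q>0$ and $C_0qs\le1$, then the expectation of $\exp(q\,\U_I[\tilde w_s])$, for a Brownian bridge on $I$ with arbitrary endpoints, is at most $\exp(C_0qsk)$.
\end{lemma}

An \emph{arc} is the restriction of a loop to a time interval $I$ within one period. Let $\sigma_t$ be the part of $\nu_t$ which does not belong to the arc. Conditionally on $\varpi$ and on everything outside $I$, the law of the arc is proportional to
\begin{equation}\label{cond}
\1_\Lambda(\omega)\,e^{\U_I}\,\mathbb W^{|I|}_{x,x'}(\mathrm d\omega)\;,
\end{equation}
where $x,x'$ are its endpoints. The same holds for a whole loop given the others, with $\mathbb L_k$ in place of $\mathbb W^{|I|}_{x,x'}$.

\subsection{Typical configurations}

We call a loop \emph{small} if its length is at most $3K$ and its diameter is at most $K^2$.

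\begin{proposition}\label{struct}
Let $\G$ be the event that $\int_0^b[\nu_t-n_X]\D t\le\eta$ and that every loop is either small or contained in $B(X,K^2)$. Then $\PP(\G)\ge1-\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: The star does not move in imaginary time.}
Let $\Xi$ be a real symmetric Lipschitz function on $\Lambda^N$, and let $\Xi_t$ be its value at $(x_j(t))_j$. In an eigenbasis of $H_N$, with eigenvalues $E_l$, the inequality $1-e^{-x}\le x$ gives
\[
\EE\,(\Xi_t-\Xi_0)^2=\frac2{Z_N}\sum_{l,l'}e^{-bE_l}\big(1-e^{-t(E_{l'}-E_l)}\big)\,|\Xi_{ll'}|^2\le2t\,\EE\,|\nabla\Xi|^2.
\]
We apply this to the real and imaginary parts of $\hat\nu(k)=\frac1N\sum_je^{-ik\cdot x_j}$ and find that $\EE\,|\hat\nu_t(k)-\hat\nu_0(k)|^2\le\min(4,2b|k|^2/N)$. Hence $\EE\,[\nu_t-\nu_0]^2\le CN^{-1/2}$. Let $\G_y$ be the event $\int_0^b[\nu_t-n_y]\D t\le\eta$. By Proposition~\ref{main3} and Markov's inequality, $\G_X$ fails with probability at most $C\sqrt\e/\eta\le\eta/2$.

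If $\G_y$ is not empty, then $B(y,r)\subset\Lambda$ for any fixed $r$, provided $N$ is large. Indeed, otherwise there is a unit ball outside $\Lambda$ at bounded distance from $y$. On this ball $\nu_t=0$ and $n_y\ge c$, which contradicts \eqref{test}. In particular only $O(N^4)$ lattice points $y$ matter. It is thus enough to fix $y$ and to bound by $e^{-cK}$ the probability that $\G_y$ holds and that some loop is neither small nor contained in $B(y,K^2)$. We condition on $\varpi$.

\step{Step 2: No long excursions.}
Since $w_1*n_y$ behaves like $M/|x|$ at infinity, there are $r_0,c_0>0$ such that $-\Delta-w_1*n_y$ has lowest Dirichlet eigenvalue $-3c_0/b$ on $B(y,r_0)$. Let $\kappa>0$ be a small constant. We call a strand \emph{loose} if $\int_0^bw_1(x_j(t)-y)\D t\le\kappa$, and \emph{bound} otherwise. A bound strand spends a time at least $\kappa/2$ in $B(y,r_1)$, where $r_1:=\max(r_0,2b/\kappa)$.

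Consider an arc, or a whole loop, which meets $k\ge K$ strands. Let $\mathcal X$ be the event that $\G_y$ holds, that at most two of these strands are bound and, in the case of an arc, that its endpoints lie in $B(y,r_1)$. We claim that
\begin{equation}\label{exc}
\PP(\mathcal X)\le CNe^{-c_0k}.
\end{equation}
We have $w_s*n_y\le Cw_1(\cdot-y)$ uniformly in $s$. By \eqref{norms}, on $\mathcal X$,
\[
\U_I[w_s]\le\int_I(w_s*\nu_t)(\omega(t))\D t\le C\kappa k+C+ks^{-3/2}\eta\;.
\]
For small fixed $s$ and $\kappa$, Lemma~\ref{khas} shows that the measure \eqref{cond} gives $\mathcal X$ a mass at most $CNe^{c_0k}$. The factor $N$ accounts for the position of a whole loop.

We next bound the total mass of \eqref{cond} from below, for exterior data which are compatible with $\mathcal X$. The function
\[
\theta(t):=\sup_{B(y,r_0)}\big(w_1*n_y-w_1*\sigma_t\big)_+
\]
depends on these data only. For $x\in B(y,r_0)$ we have $w_1(x-\cdot)\le Cw_1(y-\cdot)$. Using any path $\omega$ which realizes $\mathcal X$, we get
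\[
\int_0^b\theta(t)\D t\le\eta+\frac CN\int_Iw_1(\omega(t)-y)\D t\le\eta+C\kappa+\frac CN\le c_0
\]
if $\kappa$ is small enough. Let $h$ be the operator $-\Delta-\1_{B(y,r_0)}\,w_1*n_y$ on $B(y,2r_1)\subset\Lambda$, with Dirichlet conditions. The total mass of \eqref{cond} is at least $e^{-c_0k}e^{-|I|h}(x,x')$ for an arc, and at least $e^{-c_0k}\tr e^{-|I|h}$ for a loop. Now $|I|\ge(k-2)b$, $E(h)\le-3c_0/b$, and the ground state of $h$ is bounded from below on $B(y,r_1)$. Both quantities are therefore at least $ce^{2c_0k}$, which proves \eqref{exc}.

Suppose that a loop contains $K$ consecutive loose strands. If it has at most one bound strand, \eqref{exc} applies to the whole loop. Otherwise a run of at least $K$ loose strands lies between two distinct bound strands. In that case
\begin{equation}\label{ends}
\iint\1\big\{\omega(t_1),\omega(t_2)\in B(y,r_1)\big\}\D t_1\D t_2\ge\kappa^2/4\;,
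\end{equation}
where $t_1$ and $t_2$ run over these two strands. We integrate \eqref{exc}, for $I=[t_1,t_2]$, over $t_1$ and $t_2$, and sum over the at most $N^2$ choices of the strands. Thus, up to a probability $e^{-cK}$, no loop contains $K$ consecutive loose strands on $\G_y$.

\step{Step 3: No fast excursions.}
Consider an arc with $b\le|I|\le3Kb$ and endpoints in $B(y,r_1)$, or a whole loop of length at most $3K$. As $\U_I\ge0$ and $B(y,2r_1)\subset\Lambda$, the total mass of \eqref{cond} is at least $e^{-CK}$. For the free bridge, the expectation of $e^{2\U_I}$ is at most $e^{CK}$, by Lemma~\ref{khas} with a fixed $s$. The free bridge has diameter larger than $K^2/2$ with probability at most $e^{-cK^3}$. By the Cauchy--Schwarz inequality, the conditional probability of such a diameter is at most $Ne^{CK-cK^3}$.

This settles the loops of length at most $3K$. In a longer loop, by Step 2, each strand is preceded and followed by a bound strand within $K$ steps. Using \eqref{ends} again, we conclude that, up to a probability $e^{-cK}$, all these strands lie in $B(y,r_1+K^2/2)$.
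\end{proof}

\section{The translation inequality}\label{sec:shift}

Let $R:=K^3$, $r\in(0,1]$ and $Y\in\R^3$. The loops which meet $B(Y,R)$ form the \emph{core}, and the others form the \emph{halo}. Accordingly we write $\nu_t=\nu_t^{\rm c}+\nu_t^{\rm h}$. With a large constant $C_1$, independent of $r$, we define two events.
\begin{itemize}
\item[$\A(Y)$:] The core is contained in $B(Y,2R)$, and $\int_0^b[\nu^{\rm c}_t-n_y]\D t\le C_1\eta$ for some $y$ with $|y-Y|\le r$.
\item[$\B(Y)$:] $\A(Y)$ holds, all loops of the halo are small, and $\int_0^b[\nu^{\rm h}_t]\D t\le C_1\eta$.
\end{itemize}
Note that $\A(Y)$ depends on the core only.

\begin{lemma}\label{events}
Uniformly in $Y$, we have
\[
\G\cap\{|X-Y|\le r\}\subset\A(Y),\qquad\G\cap\A(Y)\subset\B(Y)\cap\{|X-Y|\le r+o(1)\}\;.
\]
Moreover $\A(Y)$ is empty if $|Y|>L+2$, and $\int\1_{\A(Y)}\D Y\le C$ for every configuration.
\end{lemma}

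\begin{proof}
Let $\sigma\ge0$ and $|y-Y|\le2$. A smooth cut-off, the monotonicity of $[\,\cdot\,]$ and the decay of $Q_M$ give
\begin{equation}\label{tail}
[\1_{B(Y,R/2)^c}\,\sigma]\le C\,[\sigma-n_y]+Ce^{-cR}.
\end{equation}
Hence, on $\G\cap\{|X-Y|\le2\}$, the integrals of $[\nu^{\rm h}_t]$ and $[\nu^{\rm c}_t-n_X]$ are at most $C_1\eta$. On this event the core lies in $B(Y,2R)$ and the halo consists of small loops. This gives the first inclusion. On $\G\cap\A(Y)$ we integrate $\langle\nu^{\rm c}_t,n_y\rangle_1\le\langle\nu_t,n_y\rangle_1$ over $t$ and obtain $[n_y]^2\le\langle n_X,n_y\rangle_1+C\eta$. Thus $[n_X-n_y]^2\le C\eta$ and $|X-y|=o(1)$, and the second inclusion follows. Finally, \eqref{test} shows that $\int_0^b\nu_t(B(Y,2))\D t\ge c$ on $\A(Y)$, which implies the last two assertions.
\end{proof}

\begin{proposition}[Translation inequality]\label{shift}
Fix $a\in\R^3$ and $r\in(0,1]$. Uniformly over all $Y$ such that
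\begin{equation}\label{hyp}
\big(B(Y,2R)\cap\Lambda\big)+a\subset\Lambda\qquad\text{and}\qquad\PP\big(\A(Y)\setminus\B(Y)\big)<\sqrt\eta\;\PP(\A(Y))\;,
\end{equation}
we have, as $N\to\infty$,
\[
\log\frac{\PP(\A(Y+a))}{\PP(\A(Y))}\ge-\alpha\,\big(|Y+a|^2-|Y|^2\big)-Cr-o(1)\,(1+|Y|)\;.
\]
The constant $C$ may depend on $a$, but not on $r$.
\end{proposition}

In the proof, $A\lesssim B$ and $A=\Ot(B)$ mean that $|A|\le(\log N)^CB$. Thus $K\lesssim1$ and $R\lesssim1$. All estimates are uniform in $Y$, in the cores allowed by $\A(Y)$, and in the lengths $k\le3K$.

\begin{proof}
\emph{Step 1: One loop in the field of the core.}
Fix a core allowed by $\A(Y)$, and let $M^{\rm c}$ be the total mass of $\nu_t^{\rm c}$. We apply \eqref{test} to the functions $1$ and $\xi-Y$, cut off outside $B(Y,2R)$, and get
\begin{equation}\label{moments}
M^{\rm c}=M+\Ot(\eta),\qquad\Big|\frac1b\int_0^b\!\!\int(\xi-Y)\,\nu^{\rm c}_t(\mathrm d\xi)\D t\Big|\le r+\Ot(\eta)\;.
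\end{equation}
We write a loop of length $k\le3K$ as $\omega=x+\omega^0$, where $x=\omega(0)$, and we put $d:=1+|x-Y|$. Let $\mathsf P$ be the law of the Brownian loop $\omega^0$, conditioned to have diameter at most $K^2$. This condition has probability at least $1/2$. The measure $\mathsf S:=\mathrm dx\otimes\mathsf P$ is a multiple of the restriction of $\mathbb L_k$ to small loops. It is therefore invariant under the isometries of $\R^3$ and under time shifts.

If $(\sigma_t)$ is $b$-periodic and $\int_0^b[\sigma_t]\D t\le C\eta$, then Lemma~\ref{khas} and \eqref{norms}, with $s=\eta^{2/5}$ and $I=[0,kb]$, give for each fixed $q\ge1$
\begin{equation}\label{dilute}
\sup_x\int\big(e^{q\,\U_I}-1\big)\D\mathsf P\lesssim\eta^{2/5}.
\end{equation}
The core acts on a loop of the halo through the weight
\[
\psi(\omega):=\1\{\omega\text{ avoids }B(Y,R)\}\,e^{\V(\omega)},\qquad\V(\omega):=\int_0^{kb}\big(|\cdot|^{-1}*\nu^{\rm c}_t\big)(\omega(t))\D t\;.
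\]
If $\omega$ avoids $B(Y,R)$, the part of $\nu_t^{\rm c}$ inside $B(Y,R/2)$ contributes at most $6Kb/R$ to $\V$. By \eqref{tail}, the estimate \eqref{dilute} applies to the other part. Hence
\begin{equation}\label{near}
\sup_x\int\psi^q\D\mathsf P\le C_q\;.
\end{equation}
For $|x-Y|\ge4R$ we have $\psi=e^\V$ with $\V\le1$, and Taylor's formula gives
\begin{equation}\label{far}
\V(\omega)=\frac{kbM^{\rm c}}{|x-Y|}+\Ot(d^{-2}),\qquad\psi(\omega-a)-\psi(\omega)=kbM^{\rm c}\,\frac{a\cdot(x-Y)}{|x-Y|^3}+\Ot(d^{-3})\;.
\end{equation}
The partition functions of one loop, before and after translating the core and $Y$ by $a$, are
\[
z:=\int\1_\Lambda(\omega)\,\psi(\omega)\D\mathsf S,\qquad z':=\int\1_\Lambda(\omega)\,\psi(\omega-a)\D\mathsf S\;.
\]
By \eqref{near} and \eqref{far}, both are equal to $|\Lambda|\,(1+\Ot(L^{-1}))$. We claim that
\begin{equation}\label{zz}
z'-z=k\,\Big(-\frac{2\pi}3\,bM\,\big(|Y+a|^2-|Y|^2\big)+O(r)+o(1)\,(1+|Y|)\Big)\;.
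\end{equation}
To see this, write $z'-z=\int\big(\1_\Lambda(\omega+a)-\1_\Lambda(\omega)\big)\psi(\omega)\D\mathsf S$ and $\psi=1+\V+\mathcal R$. Constants do not contribute to this integral.

For the term $\V$, let $\varrho(x):=\mathsf P(x+\omega^0\subset\Lambda)$. This function is radial, takes values in $[0,1]$, and equals $1$ for $|x|<L-K^2$. For every $t$, the image of $\1_\Lambda\mathsf S$ under $\omega\mapsto\omega(t)$ is $\varrho\D x$. With $\Phi:=|\cdot|^{-1}*\varrho$, the contribution of $\V$ is therefore
\[
k\int_0^b\!\!\int\big(\Phi(\xi+a)-\Phi(\xi)\big)\,\nu^{\rm c}_t(\mathrm d\xi)\D t\;.
\]
By Newton's theorem, $\nabla\Phi(\xi)=-\frac{4\pi}3\,\xi\,(1+O(K^2/L))$ in $\Lambda$. By \eqref{hyp}, the segment from $\xi$ to $\xi+a$ lies in $\Lambda$. In view of \eqref{moments}, this contribution has the form \eqref{zz}.

For the term $\mathcal R$, only the shell $\big||x|-L\big|\le2K^2$ matters. The integral of $|\mathcal R|$ over $|x-Y|\le4R$ is $\Ot(1)$, by \eqref{near} and the local integrability of $|x|^{-1}$. Elsewhere $\mathcal R\lesssim d^{-2}$, and the integral of $d^{-2}$ over the shell is $\Ot(1)$. So the contribution of $\mathcal R$ is $\Ot(1)$, which is enough if $|Y|\ge L^{1/2}$. If $|Y|\le L^{1/2}$, then $\V=kbM^{\rm c}/L+\Ot(L^{-3/2})$ on the shell. There $\mathcal R$ is constant up to $\Ot(L^{-5/2})$, and its contribution is $\Ot(L^{-1/2})$. This proves \eqref{zz}.

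The lengths of the loops of the halo add up to $N(1-M^{\rm c})$, and $|\Lambda|=vN$. Summing over these loops we obtain, on $\B(Y)$,
\begin{equation}\label{sumz}
\sum_i\log\frac{z_i'}{z_i}=-\alpha\,\big(|Y+a|^2-|Y|^2\big)+O(r)+o(1)\,(1+|Y|)\;.
\end{equation}

\step{Step 2: Rearranging the halo.}
With respect to the probability measure $\mathsf m:=|\Lambda|^{-1}\1_{\{x\in\Lambda\}}\mathsf S$, consider the probability densities
\[
p(\omega):=\frac{|\Lambda|}z\,\1_\Lambda(\omega)\,\psi(\omega),\qquad p'(\omega):=\frac{|\Lambda|}{z'}\,\1_\Lambda(\omega)\,\psi(\omega-a)\;.
\]
Let $g:=p'-p=g_+-g_-$ and $\vartheta:=g_-/p\in[0,1]$, with $\vartheta=0$ where $p=0$. Independently for each loop $\omega$ of the halo, we keep $\omega$ with probability $1-\vartheta(\omega)$, and otherwise replace it by a sample from the normalized measure $g_+\mathsf m$. This operation transforms the law $p\,\mathsf m$ into $p'\mathsf m$.

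Let $\U^{\rm h}$ be the part of $\U$ which involves only strands of the halo, and let $\U^{\rm h}_{\rm new}$ be its value after this operation. In \eqref{FK}, fix $\varpi$, the set of cycles which belong to the core, and the core. Up to a factor which depends on the lengths only, the integral over the halos made of small loops equals $\int e^{\U^{\rm h}}\prod_iz_i\,p_i\D\mathsf m_i$. For the translated core and the center $Y+a$, it equals
\[
\int e^{\U^{\rm h}}\prod_iz_i'\,p_i'\D\mathsf m_i=\int\EE_{\rm new}\big(e^{\U^{\rm h}_{\rm new}}\big)\prod_iz_i'\,p_i\D\mathsf m_i\;,
\]
where $\EE_{\rm new}$ is the average over the replacements. The translated core lies in $\Lambda$ by \eqref{hyp}, satisfies $\A(Y+a)$, and has the same weight as the original one. Consequently
\[
\PP(\A(Y+a))\ge\EE\Big(\1_{\B(Y)}\,\EE_{\rm new}\exp\Big(\sum_i\log\frac{z_i'}{z_i}+\U^{\rm h}_{\rm new}-\U^{\rm h}\Big)\Big)\;.
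\]
By \eqref{hyp}, $\PP(\B(Y))\ge(1-\sqrt\eta)\,\PP(\A(Y))$. In view of Jensen's inequality and \eqref{sumz}, it remains to show that
\begin{equation}\label{goal}
\EE\big(\1_{\B(Y)}\,(\EE_{\rm new}\,\U^{\rm h}_{\rm new}-\U^{\rm h})\big)\ge-o(1)\,(1+|Y|)\;\PP(\A(Y))\;.
\end{equation}

\step{Step 3: Two independent loops.}
From now on, $L^q$ norms refer to $\mathsf m$ or $\mathsf m\otimes\mathsf m$. By \eqref{far} and \eqref{zz}, $g\lesssim d^{-2}$ for $|x-Y|\ge4R$. In this region $p\ge1/2$ for loops contained in $\Lambda$. Since $\vartheta\le1$ and $R\lesssim1$, we have $\vartheta\lesssim d^{-2}$ everywhere. Using \eqref{near} for $|x-Y|\le4R$, we find
\begin{equation}\label{Lq}
\begin{gathered}
\|p\|_{L^q}\le C_q,\qquad\|p-1\|_{L^2}\lesssim L^{-1/2},\qquad\|\vartheta\|_{L^{3/2}}\lesssim L^{-2},\\
\|g\|_{L^1}\lesssim L^{-2},\qquad\|g\|_{L^2}\lesssim L^{-3/2}.
\end{gathered}
\end{equation}
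If $|Y|\le L^{1/2}$, then $g$ is almost odd under $\omega\mapsto-\omega$:
\begin{equation}\label{odd}
\big\|g-kbM^{\rm c}\,a\cdot x/|x|^3\big\|_{L^1}\lesssim L^{-5/2}.
\end{equation}
Indeed, the region $|x|\le2L^{1/2}$ contributes $\Ot(L^{-5/2})$, and the layer $|x|\ge L-K^2$ contributes $\Ot(L^{-3})$. In between, the difference is $\Ot(L^{1/2}|x|^{-3})$, by \eqref{far} and \eqref{zz}.

Let $N^{-1}U(\omega_1,\omega_2)$ be the interaction of two small loops. Thus $U$ is a sum of $k_1k_2$ time integrals of the Coulomb kernel. Integrating first over $\omega_1(0)\in\Lambda$, we get from Minkowski's inequality
\begin{equation}\label{UL}
\sup_{\omega_2}\|U(\cdot,\omega_2)\|_{L^2}\lesssim L^{-1}.
\end{equation}
Let $U_1(\omega_2)$ be the average of $U$ when $\omega_1$ is replaced, and define $U_2(\omega_1)$ similarly. We drop the non-negative interaction of two replaced loops. The average change of $U$ is then at least
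\[
\Theta:=-(\vartheta_1+\vartheta_2-\vartheta_1\vartheta_2)\,U+\vartheta_1(1-\vartheta_2)\,U_1+\vartheta_2(1-\vartheta_1)\,U_2\;.
\]
We claim that
\begin{equation}\label{Theta}
\|\Theta\|_{L^{3/2}}\lesssim L^{-3},\qquad\iint\Theta\,p_1p_2\D\mathsf m\D\mathsf m\lesssim L^{-7/2}\,(1+|Y|)\;.
\end{equation}
By \eqref{Lq} and \eqref{UL}, the $L^{3/2}$ norms of $\vartheta_1U$ and $\vartheta_1U_1$ are $\Ot(L^{-3})$. This gives the first bound, and also the second one if $|Y|\ge L^{1/2}$. Let $|Y|\le L^{1/2}$. Since $p'=(1-\vartheta)p+g_+$, the estimates \eqref{Lq} and \eqref{UL} yield
\[
\iint\Theta\,p_1p_2=\iint U\,\big(p_1'p_2'-p_1p_2-g_{1,+}\,g_{2,+}\big)=\iint U\,(g_1+g_2)+\Ot(L^{-7/2})\;.
\]
The function $\omega_1\mapsto\int U(\omega_1,\omega_2)\,\mathsf m(\mathrm d\omega_2)$ is even and is $\Ot(L^{-1})$. By \eqref{odd}, the last integral is $\Ot(L^{-7/2})$, and \eqref{Theta} is proved.

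Let $N^{-1}U_0(\omega)$ be the interaction between the strands of one loop. It depends on $\omega^0$ only. Before the conditioning on the diameter, the difference of two strands at a given time is Gaussian with variance bounded from below. Hence $\|U_0\|_{L^2}\lesssim1$. The average change of $U_0$ is at least $-\vartheta U_0$, and
\begin{equation}\label{self}
\|\vartheta U_0\|_{L^{3/2}}\lesssim\|d^{-2}\|_{L^{3/2}}\,\|U_0\|_{L^{3/2}}\lesssim L^{-2}.
\end{equation}

\step{Step 4: Two loops in the Gibbs measure.}
For $1\le i<j\le N$, let $\B_{ij}$ be the following event: $\A(Y)$ holds, all loops of the halo are small, $i$ and $j$ are labels of loops of the halo, and the measure $\sigma_t$ of the rest of the halo satisfies $\int_0^b[\sigma_t]\D t\le C_1\eta$. Let $\Theta_{ij}$ be equal to $\Theta(\omega_i,\omega_j)$ on $\B_{ij}$, and to zero elsewhere. By the monotonicity of $[\,\cdot\,]$, the event $\B(Y)$ implies $\B_{ij}$ for every pair of loops of the halo.

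Condition on $\B_{ij}$, on $\varpi$ and on all other loops. The density of $(\omega_i,\omega_j)$ with respect to $\mathsf m\otimes\mathsf m$ is then proportional to $p_ip_j\,e^{\U_{ij}}$, where $\U_{ij}\ge0$ is the part of $\U^{\rm h}$ which involves one of these two loops. We apply \eqref{dilute} first to $\omega_j$, with $\omega_i$ added to $\sigma_t$, and then to $\omega_i$. This gives
\[
\big\|e^{\U_{ij}}-1\big\|_{L^8}^8\le\iint\big(e^{8\,\U_{ij}}-1\big)\D\mathsf m\D\mathsf m\lesssim\eta^{2/5}.
\]
The conditional density is therefore bounded in $L^4$, and its distance to $p_ip_j$ in $L^4$ is $\Ot(\eta^{1/20})$. From \eqref{Theta} and H\"older's inequality we deduce that
\[
\EE\,\Theta_{ij}\lesssim\frac{L^{-1/2}(1+|Y|)+\eta^{1/20}}N\;\PP(\A(Y)),\qquad\EE\,|\Theta_{ij}|^{9/8}\lesssim N^{-9/8}\,\PP(\A(Y))\;.
\]
The second bound and \eqref{hyp} give $\EE\big(\1_{\A(Y)\setminus\B(Y)}|\Theta_{ij}|\big)\lesssim N^{-1}\eta^{1/18}\,\PP(\A(Y))$. Hence
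\[
\Big|\frac1N\sum_{i<j}\EE\big(\1_{\B(Y)}\,\Theta_{ij}\big)\Big|\le o(1)\,(1+|Y|)\;\PP(\A(Y))\;.
\]
In the same way, the conditional density of a single loop is bounded in $L^4$. By \eqref{self}, the terms $N^{-1}\vartheta U_0$ contribute $\Ot(L^{-2})\,\PP(\A(Y))$ in total. This proves \eqref{goal}, and the proposition.
\end{proof}

\section{The mixed condensate below $T_c$}\label{sec:mixed}

\begin{proposition}\label{gauss}
The law of $X$ converges weakly to $(\alpha/\pi)^{3/2}e^{-\alpha|y|^2}\D y$.
\end{proposition}

\begin{proof}
\emph{Step 1: Tightness.}
Take $r=1$, and let $a$ be one of the six unit vectors parallel to the coordinate axes. The six sets
\[
\mathcal D_a:=\{Y\;:\;|Y|\ge\ell,\ -a\cdot Y\ge|Y|/2\}
\]
cover $\{|Y|\ge\ell\}$. For $Y\in\mathcal D_a$, the first condition in \eqref{hyp} holds. This is clear if $|Y|\le L/2$, and otherwise $|x+a|\le|x|$ for all $x\in B(Y,2R)$. Moreover $|Y|^2-|Y+a|^2\ge|Y|-1$. We apply Proposition~\ref{shift} if the second condition in \eqref{hyp} holds, and Lemma~\ref{events} if it fails. For $\ell$ and $N$ large, this gives
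\[
\PP(\A(Y))\le e^{-\alpha\ell/2}\,\PP(\A(Y+a))+\eta^{-1/2}\,\PP(\A(Y)\setminus\G)\qquad\forall\,Y\in\mathcal D_a\;.
\]
We integrate over $Y$ and sum over $a$. By Lemma~\ref{events} and Proposition~\ref{struct},
\[
\PP(|X|\ge\ell+1)\le\eta+C\int_{|Y|\ge\ell}\PP(\A(Y))\D Y\le Ce^{-\alpha\ell/2}+C\sqrt\eta\;.
\]

\step{Step 2: Identification of the limit.}
Let $\gamma$ be the limit of the law of $X$ along a subsequence. Fix $Y$, $a$ and $r$. By Lemma~\ref{events},
\[
\liminf\PP(\A(Y))\ge\gamma(B(Y,r)),\qquad\limsup\PP(\A(Y+a))\le\gamma\big(\overline B(Y+a,r)\big)\;.
\]
If $\gamma(B(Y,r))>0$, then \eqref{hyp} holds for large $N$, because $\PP(\A(Y)\setminus\B(Y))\le\eta$. Hence, in all cases,
\[
\gamma\big(\overline B(Y+a,r)\big)\,e^{\alpha|Y+a|^2}\ge e^{-Cr}\,\gamma(B(Y,r))\,e^{\alpha|Y|^2}.
\]
We multiply by $g(Y)/|B(0,r)|$, where $g\ge0$ is continuous with compact support, integrate over $Y$, and let $r\to0$. The measure $\tilde\gamma:=e^{\alpha|y|^2}\gamma$ then satisfies $\int g(y-a)\D\tilde\gamma\ge\int g\D\tilde\gamma$. As $a$ and $g$ are arbitrary, $\tilde\gamma$ is translation invariant. It is therefore a multiple of the Lebesgue measure.
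\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theo}]
The map $y\mapsto|Q^y\rangle\langle Q^y|$ is bounded and continuous in operator norm. By Proposition~\ref{gauss}, $\EE\,|Q^X\rangle\langle Q^X|$ converges to $\rho_\infty$, and by Proposition~\ref{main3} so does $\rho_N$. Since $\EE\,[\nu-n_X]^2\to0$, the convergence of $\nu$ follows from \eqref{test}. This proves~(iv).
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The operator $\rho_\infty$ has trace $M<1$. The missing mass is the halo, which spreads over $\Lambda$, so the convergence in (iv) cannot hold in trace norm. The closure of the range of $\rho_\infty$ contains all translates of $Q_M$, so that its rank is infinite for every $T\in(0,T_c)$. This differs from the model of \cite{ADS}, where the minimizers are pure at low temperature and become mixed by filling excited levels of the mean-field Hamiltonian. In the Bose gas, the profile of the star is always a zero temperature ground state, and the mixing comes from the thermal fluctuations of its center.

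It is the halo which holds the star in place. As $T\to0$, its mass $1-M$ is exponentially small, and the variance $1/(2\alpha)$ of each coordinate of the center diverges.

Several questions are left open. We have not described the Gibbs state at $T=T_c$. For $v>v_*$, this requires a comparison of the two phases beyond the leading order. The symmetry of the ball was used in Newton's theorem and in \eqref{odd}, and other containers would need an additional argument. Finally, our results do not bear on the uniqueness problem raised in \cite{ADS}, which concerns a different functional.

\appendix
\section{Proof of Lemma~\ref{khas}}

We follow Khas'minskii's argument, cf.~\cite{Si}. Since $\tilde w_s\le|x|^{-1}$ and $\int\tilde w_s=4\pi s^2$, we have
\[
\|e^{\tau\Delta}\tilde w_s\|_{L^\infty}\le C\min\big(\tau^{-1/2},s^2\tau^{-3/2}\big)\;.
\]
The right hand side is decreasing in $\tau$, and its integral over $(0,\infty)$ is $Cs$. Let $t_1$ be the right endpoint of $I$. Given the bridge up to a time $t_0$, the point $\omega(t)$, for $t>t_0$, is distributed according to a heat kernel at a time $\tau\ge\frac12\min(t-t_0,t_1-t)$.

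Cut $I$ into at most $k$ consecutive intervals $J$ of length at most $b$. On such an interval, the integrand of $\U_I[\tilde w_s]$ has the form $V_t=(\tilde w_s*\sigma_t')(\omega(t))$. Here $\sigma'_t$ has mass at most $2$, and it is determined by the path before the beginning of $J$. Hence, for every $t_0\in J$, the conditional expectation of $\int_{J\cap\{t>t_0\}}V_t\D t$, given the path up to $t_0$, is at most $C_0s/2$, with an absolute constant $C_0$. We expand the exponential into time-ordered integrals and use this bound repeatedly. Given the path before $J$, the expectation of $\exp(q\int_JV_t\D t)$ is then at most $(1-C_0qs/2)^{-1}\le e^{C_0qs}$. Applying this to the intervals $J$ one after the other, starting from the last one, proves the lemma.\qed

\end{document}
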